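\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\newtheorem{exs}[equation]{Examples}

\newcommand{\g}{\mathfrak g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathbb O}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GR}{\mathbf{Gr}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\step}[2]{\medbreak\noindent\textbf{Step #1.}\ {\it #2}\smallbreak}

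\begin{document}

\title[INSTANTON MODULI SPACES]
{ADJOINT CRYSTALS \\ AND THE COORDINATE RINGS OF \\ INSTANTON MODULI SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We describe the ring of regular functions on the moduli space of framed $G$-instantons, for every simple group $G$ and every instanton number. We find a minimal set of generators, confirming a prediction from gauge theory, and deduce that the Uhlenbeck space is normal. The character of the ring, which is Nekrasov's $K$-theoretic partition function, is expressed as a sum over tableaux with entries in the level 1 adjoint crystal.
\end{abstract}
\maketitle

\section{Introduction}

Since the work of Nekrasov \cite{Ne}, supersymmetric gauge theory has produced many precise predictions about the moduli space $\M$ of framed $G$-instantons of charge $n$ on $\C^2$. Several of them concern the ring $\A=\C[\M]$ and its character $Z_n$ for the group $G\times(\C^*)^2$. The basic example is $n=1$. There $\M$ is the product of $\C^2$ with the minimal nilpotent orbit in $\g=\operatorname{Lie}G$, and
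\begin{equation}\label{eq:one}
Z_1=\frac{1}{(1-q_1)(1-q_2)}\sum_{j\ge0}(q_1q_2)^j\ch L_\g(j\theta),
\end{equation}
where $\theta$ is the highest root \cite{VP,BHM}. For larger $n$ and classical $G$, the ADHM construction turns the study of $\A$ into invariant theory (see \cite{NY,CB,Ch}). No such construction is known for the exceptional groups. For them, $Z_n$ has been computed from conjectural blowup equations \cite{KS} and from the monopole formula \cite{CFHM}; related mathematical results are in \cite{BF,BFN}. Expansions of these series, in \cite{HMR} for $n=2$ and in \cite{CFHM} in general, led to the prediction that $\A$ is minimally generated by the $G\times SL_2$-module
\begin{equation}\label{eq:conj}
\bigoplus_{p=1}^{n}S^p\C^2\ \oplus\ \bigoplus_{p=0}^{n-1}\g\ot S^p\C^2 .
\end{equation}
A related question is whether the Uhlenbeck space of Braverman, Finkelberg and Gaitsgory \cite{BFG}, an affine partial compactification of $\M$, is normal. To our knowledge, neither the generators nor normality has been established for the exceptional groups when $n\ge2$.

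\medskip
We settle both questions, and give a positive formula for $Z_n$, by one argument for \textbf{all} simple groups. The starting point is an idea of Benkart, Frenkel, Kang and Lee \cite{BFKL}. They replaced the vector representations, on which the older path models of the basic representation $L$ of $\widehat\g$ were built, by the module
\begin{equation}\label{eq:V}
V=\C\oplus\g,
\end{equation}
which exists in every type. We use the same module in place of the ADHM data. An instanton of charge one centered on a given line $z=x$ is a vector of $V$. Its component in $\g$ lies in the minimal orbit, and its component in the trivial summand records its position on the line. A general instanton of charge $n$ is a product of $n$ such vectors, multiplied as fields in $L$.

\medskip
Filtering $\A$ by the degrees in these $n$ vectors, we show in Theorem \ref{thm:main} that the quotients are free modules over rings of partially symmetric polynomials, with fibers dual to generalized Demazure modules. Theorem \ref{thm:gen} proves \eqref{eq:conj}, and Corollary \ref{cor:normal} gives normality. Theorem \ref{thm:char} writes $Z_n$ as a sum over Young diagrams filled with elements of the crystal of $V$, weighted by the energy function. We do not address the blowup equations or the monopole formula themselves.

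\medskip
Our filtration is modeled on one of Feigin and Stoyanovsky \cite{FS}. The device of moving computations to the highest root by means of $\g[z]$ appears in E.~Feigin's work \cite{Fe}, and families of Demazure modules over configurations of points are studied in \cite{DFF}. The facts about generalized Demazure modules that we need are due to Lakshmibai, Littelmann and Magyar \cite{LLM}.

\medskip
Section 2 collects the results that we quote. In Section 3 we construct the filtration and identify its quotients, assuming one divisibility property, which is proved in Section 4. Generators and normality are treated in Section 5, and the character in Section 6.

\section{Basics on Instantons and Paths}

Let $G$ be a simple, simply connected complex algebraic group with dual Coxeter number $h^\vee$. Normalize the invariant form on $\g$ by $(\theta,\theta)=2$, and write $L_\g(\mu)$ for the simple module of highest weight $\mu$. The orbit $\OO$ of a highest root vector $e_\theta$ has dimension $2h^\vee-2$. By \cite{VP}, $\C[\OO]=\bigoplus_{j\ge0}L_\g(j\theta)^*$, where the $j$th summand consists of the restrictions of forms of degree $j$ on $\g$.

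\medskip
Let $L=\bigoplus_{d\ge0}L_d$ be the basic representation of the untwisted affine algebra $\widehat\g$, with highest weight $\Lambda_0$ and highest weight vector $\one$. Put $L^*=\bigoplus L_d^*$ and $\widehat L=\prod L_d$, and let $\one^*\in L_0^*$ be dual to $\one$. For $\xi\in\g$ write $\xi_{(m)}=\xi\ot z^m$. We identify the module \eqref{eq:V} with $L_0\oplus L_1$ by
$$s+\xi\ \longmapsto\ s\one+\xi_{(-1)}\one .$$
As $L$ is a vertex algebra \cite{FB}, each $a\in L$ has a field $a(x)$. For $v=s+\xi$ it is $v(x)=s+\sum_m\xi_{(m)}x^{-m-1}$. The vertex operator construction \cite{FK}, applied to the copy of $\widehat{\mathfrak{sl}}_2$ attached to $\theta$, gives
\begin{equation}\label{eq:FK}
\begin{gathered}
e_\theta(x_1)\cdots e_\theta(x_c)\one=\prod_{i<j\le c}(x_i-x_j)^2\;w_c(x),\\
w_c(x)=\exp\Big(\sum_{m\ge1}\frac{x_1^m+\dots+x_c^m}{m}\,\theta^\vee_{(-m)}\Big)w_c .
\end{gathered}
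\end{equation}
Here and below, $w_c$ $(c\in\mathbb Z)$ is an extremal vector of weight $\Lambda_0+c\theta-c^2\delta$. In particular $\xi_{(-1)}^2\one=0$ for $\xi\in\OO$.

Let $\mathcal C=\{s+\xi\mid s\in\C,\ \xi\in\OO\}\subset V$, and let $K_j$ be the space of regular functions of degree $j$ on this cone. Then
\begin{equation}\label{eq:K}
\C[\mathcal C]=\bigoplus_{j\ge0}K_j,\qquad K_j\cong\bigoplus_{i=0}^jL_\g(i\theta)^* .
\end{equation}

\medskip
The group $G(\!(z)\!)$ acts projectively on $L$, and the affine Grassmannian $\Gr=G(\!(z)\!)/G[[z]]$ is embedded in $\PP(L)$ as the orbit of $[\one]$. The subgroup $G[[z]]$ acts linearly, fixes $\one$, and preserves $V$ and $\mathcal C$. Every vector of $\mathcal C$ gives a point of $\Gr$. Indeed, $\xi\in\OO$ is conjugate to an extremal vector, and
\begin{equation}\label{eq:exp}
s+\xi=s\exp\big(s^{-1}\xi_{(-1)}\big)\one\qquad(s\ne0).
\end{equation}

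Similarly, $G(\!(z^{-1})\!)$ acts projectively on $\widehat L$, and $G[z]$ acts linearly and fixes $\one$. Kashiwara's scheme $\GR=G(\!(z^{-1})\!)/G[z]$ is embedded in $\PP(\widehat L)$ as the orbit of $[\one]$ \cite{Ka,BFG}. It classifies $G$-bundles on $\PP^1$ trivialized on the formal neighborhood of $\infty$. The kernel $G^-$ of $G[[z^{-1}]]\to G$ acts linearly and fixes $\one^*$. The map $S\mapsto[S\one]$ identifies $G^-$ with the open part of $\GR$ on which $\one^*\neq0$. In both representations, if $\xi$ is a root vector, then $\exp(\xi\ot f)$ acts by the exponential series.

\medskip
Fix $n\ge1$. Let $\M$ be the moduli space of $G$-bundles of instanton number $n$ on $\PP^2$, trivialized on the line at infinity. The group $G\times GL_2$ acts on it. After a choice of linear coordinates $(z,y)$ on $\C^2$, the same space classifies bundles on $\PP^1\times\PP^1$ trivialized on the two lines $z=\infty$ and $y=\infty$.

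Such a bundle is trivial on the vertical line $\{z\}\times\PP^1$ for all $z$ in an open set $\Omega\ni\infty$. The trivialization on $y=\infty$ extends uniquely to a \emph{canonical trivialization} on $\Omega\times\PP^1$, and the same holds in families. Restriction to the horizontal lines therefore defines a map from the $y$-line to $\GR$.

\begin{thm}[\cite{At}, {\cite[\S\S2--4]{BFG}}]\label{thm:BFG}
The space $\M$ is a smooth irreducible variety of dimension $2h^\vee n$. The construction above identifies it with the space of maps $\PP^1\to\GR$ of degree $n$ that send $\infty$ to $[\one]$.
\end{thm}

A point of $\M$ is thus a \emph{Pl\"ucker polynomial}
$$\Psi(y)=y^n\one+y^{n-1}\Psi_1+\dots+\Psi_n,\qquad\Psi_c\in\widehat L,$$
all of whose values are nonzero and lie over $\GR$. The group $G[z]$ acts on $\M$ by $\Psi\mapsto g\Psi$. The functions $\la u,\Psi_c\ra$ with $u\in L^*$ are the \emph{Pl\"ucker coordinates}. Rescaling $z$ and $y$ gives $\A=\C[\M]$ a bigrading, in which $\la u,\Psi_c\ra$ has bidegree $(d,c)$ for $u\in L_d^*$.

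The \emph{Uhlenbeck space} $\mathcal U$ is defined in \cite[\S4]{BFG} as a closure of $\M$, using quasi-maps for all choices of coordinates at once. We give it the reduced structure and need only the following properties. It is an affine variety, it contains $\M$ as a dense open subset, and the Pl\"ucker coordinates for every choice of $(z,y)$ extend to regular functions on it.

\medskip
We next recall the crystal of $V$. As a crystal for $\g$ it is $\B=\B(\theta)\sqcup\{\emptyset\}$, where $\B(\theta)$ is the crystal of the adjoint representation. Let $b_\alpha$ be its element of weight $\alpha$, for a root $\alpha$. The $0$-arrows are $b_{-\theta}\to\emptyset\to b_\theta$, together with $b_\alpha\to b_{\alpha+\theta}$ whenever $\alpha+\theta$ is a root. We use Kashiwara's tensor product rule: $\tilde f_i$ acts on the first factor of $b\ot b'$ exactly when $\varphi_i(b)>\varepsilon_i(b')$. The \emph{energy function} $H:\B\ot\B\to\mathbb Z$ is normalized by $H(\emptyset\ot\emptyset)=0$ and is unchanged by $\tilde f_i$ for $i\ne0$. It decreases by one when $\tilde f_0$ acts on the first factor, and increases by one when $\tilde f_0$ acts on the second.

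\begin{thm}[\cite{BFKL,KMN}]\label{thm:path}
The crystal $\B$ is perfect of level $1$. The crystal $\B(\Lambda_0)$ of $L$ is the set of paths $\mathbf p=\cdots\ot p_1\ot p_0$ with $p_k\in\B$ and $p_k=\emptyset$ for large $k$. The weight of $\mathbf p$ is
$$\Lambda_0+\sum_k\wt p_k-E(\mathbf p)\delta,\qquad E(\mathbf p)=\sum_{k\ge1}k\,H(p_k\ot p_{k-1}).$$
\end{thm}

Let $\mathbf u=\cdots\ot\emptyset\ot\emptyset$ be the highest path. The element $\omega=s_\theta s_0$ of the affine Weyl group is the translation by $-\theta$, so $w_{-c}$ has weight $\omega^c\Lambda_0$, and $\ell(\omega^c)=c\,\ell(\omega)$ for $c\ge0$. Fix a reduced expression $s_\theta=s_{i_1}\cdots s_{i_r}$. Let $\partial_if=(f-e^{-\alpha_i}s_if)/(1-e^{-\alpha_i})$ be the Demazure operators, and put
$$\partial=\partial_{i_1}\cdots\partial_{i_r}\partial_0,\qquad
\mathfrak F X=\{\tilde f_{i_1}^{a_1}\cdots\tilde f_{i_r}^{a_r}\tilde f_0^{a_0}b\mid b\in X,\ a_m\ge0\}\setminus\{0\}.$$
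The next statement is a special case of the standard monomial theory of \cite{LLM}; see also \cite[\S2]{Na} for this form of it.

\begin{thm}[\cite{LLM}]\label{thm:LLM}
Let $k_1,\dots,k_n\ge0$. The module generated by $w_{-1}^{\ot k_1}\ot\cdots\ot w_{-n}^{\ot k_n}$ under the Borel subalgebra of $\widehat\g$ has character
$$\partial\big(e^{k_1\Lambda_0}\,\partial\big(e^{k_2\Lambda_0}\cdots\partial(e^{k_n\Lambda_0})\cdots\big)\big).$$
This character is also the sum of $e^{\wt b}$ over the elements $b$ of
$$\mathfrak F\big(\mathbf u^{\ot k_1}\ot\mathfrak F\big(\mathbf u^{\ot k_2}\ot\cdots\ot\mathfrak F(\mathbf u^{\ot k_n})\cdots\big)\big).$$
\end{thm}

\section{A Uniform Description of the Coordinate Ring}

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n\ge0)$ be a partition. Let $c_1\le\dots\le c_k$ be the lengths of its columns, so that $k=\lambda_1$, and set
$$\D_\lambda=U(\g[z])\,(w_{c_1}\ot\cdots\ot w_{c_k})\subset L^{\ot k}.$$
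This is a finite-dimensional $G$-module, graded by the total degree in $L^{\ot k}$. Let $R=\C[x_1,\dots,x_n]$, and let $R^\lambda$ be the ring of invariants of the stabilizer of $\lambda$ in the symmetric group $\mathfrak S_n$.

\begin{thm}\label{thm:main}
The ring $\A$ has a filtration by bigraded $G$-submodules, indexed by the partitions with at most $n$ parts, such that
$$\gr_\lambda\A\cong R^\lambda\ot\D_\lambda^* .$$
Here $x_i$ has bidegree $(1,0)$, and the dual of the degree $d$ part of $\D_\lambda$ has bidegree $(d,|\lambda|)$.
\end{thm}

\begin{exs}
(1) For a single row, $\D_{(j)}=\bigoplus_{i\le j}L_\g(i\theta)$, with the $i$th summand in degree $i$. For $n=1$ the theorem therefore reduces to \eqref{eq:one}.

(2) For a single column, $\D_{(1^c)}$ is a Demazure submodule of $L$ of dimension $(\dim V)^c$.

(3) The functions of bidegree $(*,0)$ form the ring $R^{\mathfrak S_n}$. Those of bidegree $(*,1)$ form the module $R^{\mathfrak S_1\times\mathfrak S_{n-1}}\ot V^*$.
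\end{exs}

\noindent{\it Proof of Theorem \ref{thm:main}.}
We first parametrize general instantons by vectors of $V$. We then construct functions on $\M$ and show that their leading terms fill the quotients.

Let $x=(x_1,\dots,x_n)$ have distinct coordinates, and put $P(z)=\prod_i(z-x_i)$. Define
$$\mu_x:L^{\ot n}\to\widehat L,\qquad a_1\ot\cdots\ot a_n\mapsto a_1(x_1)\cdots a_n(x_n)\one .$$
The matrix coefficients on the right are understood as rational functions of $x$. They have poles only on the diagonals and do not depend on the order of the factors. The group $\Gamma=G(\C[z,1/P])$ acts projectively on the $i$th factor of $L^{\ot n}$ through expansion in $z-x_i$, and on $\widehat L$ through expansion at $\infty$.

\step{1}{The map $\mu_x$ is injective. It intertwines the projective actions of $\Gamma$ and the linear actions of $G[z]$.}

For $u\in L^*$ and $\xi\in\g$, consider the rational function
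$$z\mapsto\la u,\xi(z)a_1(x_1)\cdots a_n(x_n)\one\ra .$$
Its poles are among the $x_i$ and $\infty$. Its expansion at $x_i$ is given by the action of $\xi(z-x_i)$ on $a_i$, and its expansion at $\infty$ by the action of $\xi(z)$ on $\widehat L$. By the residue theorem, $\mu_x$ commutes with $\xi\ot f$ for every $f\in\C[z,1/P]$.

The ring $\C[z,1/P]$ is dense in $\bigoplus_i\C(\!(z-x_i)\!)$, so these operators act irreducibly on $L^{\ot n}$. Since $\mu_x(\one^{\ot n})=\one$, the kernel is zero. The rings $\C[z]$ and $\C[z,1/P]$ are Euclidean, so $G[z]$ and $\Gamma$ are generated by the elements $\exp(\xi\ot f)$ with $\xi$ a root vector \cite[\S8]{St}. This gives the second assertion.

\medskip
Let $X$ be the variety of pairs $(v,x)$, where $v=(v_1,\dots,v_n)\in\mathcal C^n$ and $x$ has distinct coordinates. We write $v_i=s_i+\xi_i$.

\step{2}{There is a dominant $\mathfrak S_n$-invariant morphism $\iota:X\to\M$ that sends $(v,x)$ to}
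\begin{equation}\label{eq:iota}
\Psi(y)=\prod_{i=1}^n\big(y+v_i(x_i)\big)\,\one .
\end{equation}

Each $y\mapsto[y+v_i]$ is a morphism $\PP^1\to\Gr$ with value $[\one]$ at $\infty$. Use it to modify the trivial bundle on $\PP^1\times\PP^1$ along the line $z=x_i$. The result is a framed bundle, and its given trivialization away from these lines is the canonical one. By \eqref{eq:exp}, for $y\ne-s_i$ the modification at $x_i$ is
\begin{equation}\label{eq:glue}
\exp\Big(\frac{\xi_i}{(y+s_i)(z-x_i)}\Big)\,G[[z-x_i]].
\end{equation}
Every $G$-bundle on the affine line is trivial. Hence for each $y$ there is $\gamma\in\Gamma$ whose expansion at each $x_i$ takes $[\one]$ to $[y+v_i]$. The corresponding point of $\GR$ is $\gamma[\one]$, and by Step 1 it is spanned by the nonzero vector \eqref{eq:iota}. Thus \eqref{eq:iota} is the Pl\"ucker polynomial of our bundle. It depends regularly on $(v,x)$, so $\iota$ is a morphism.

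The coefficient $\Psi_1=\sum_iv_i(x_i)\one$ determines $\sum_i\xi_i/(z-x_i)$, and hence the pairs $(\xi_i,x_i)$ up to order. The $s_i$ are then determined, because $\mu_x$ is injective. So $\iota$ has finite fibers. As $\dim X=2h^\vee n$, Theorem \ref{thm:BFG} shows that $\iota$ is dominant.

\medskip
From now on we regard $\A$ as a ring of $\mathfrak S_n$-invariant functions on $X$.

\step{3}{For $Y\in\C[z]$, the substitution $s_i\mapsto s_i+Y(x_i)$ preserves $\A$. Moreover, $\A$ contains the function}
\begin{equation}\label{eq:Phi}
\Phi_{c,u,\phi}=\sum_{J\subset\{1,\dots,n\},\ |J|=c}\phi(x_i:i\notin J)\,\Big\la u,\prod_{i\in J}v_i(x_i)\one\Big\ra
\end{equation}
{\it whenever $0\le c\le n$, $u\in L^*$, and $\phi$ is a symmetric polynomial in $n-c$ variables.}
\smallbreak

The shear $(z,y)\mapsto(z,y+Y(z))$ is an automorphism of $\C\times\PP^1$. It preserves each vertical line and fixes the line $y=\infty$ pointwise. Given a framed bundle, restrict it to $\C\times\PP^1$ and pull it back by the shear. Then glue it to the trivial bundle on $\Omega\times\PP^1$ by the canonical trivialization. This construction works in families and depends algebraically on $Y$. It therefore preserves the instanton number and defines an automorphism of $\M$. For $Y=tz$ it is the action of a unipotent element of $GL_2$.

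For the bundle $\iota(v,x)$, the shear replaces $y$ by $y+Y(z)$ in \eqref{eq:glue}. For general $y$, replacing $Y(z)$ further by $Y(x_i)$ changes the exponent by a multiple of $\xi_i$ that is regular at $x_i$, so it does not change the coset. This proves the first assertion.

Applied to $\la u,\Psi(0)\ra$, the substitution gives
\begin{equation}\label{eq:shear}
\sum_J\ \prod_{i\notin J}Y(x_i)\,\Big\la u,\prod_{i\in J}v_i(x_i)\one\Big\ra\ \in\A .
\end{equation}
Rescaling $Y$ separates the terms according to $|J|$. The products $Y(x_1)\cdots Y(x_{n-c})$ span the symmetric polynomials in $n-c$ variables. Hence every $\Phi_{c,u,\phi}$ is a linear combination of functions \eqref{eq:shear}.

\step{4}{We have $\dim\D_\lambda=\prod_i\dim K_{\lambda_i}$.}

Let $k_c=\lambda_c-\lambda_{c+1}$ be the number of columns of length $c$. The generating vector in Theorem \ref{thm:LLM} is a lowest weight vector for $\g$, and $s_\theta$ takes it to a multiple of the generator of $\D_\lambda$. So the module in that theorem is $\D_\lambda$. Put $q_1=e^{-\delta}$ and $\mathsf D_j=e^{-j\Lambda_0}\,\partial\,e^{j\Lambda_0}$. The character of $\D_\lambda$ as a graded $G$-module is then
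\begin{equation}\label{eq:chD}
\ch\D_\lambda=\mathsf D_{\lambda_1}\mathsf D_{\lambda_2}\cdots\mathsf D_{\lambda_n}(1).
\end{equation}
We have $\partial_0e^{j\Lambda_0}=e^{j\Lambda_0}\sum_{i=0}^jq_1^ie^{i\theta}$, and $s_\theta(i\theta)$ is the lowest weight of $L_\g(i\theta)$. Therefore
$$\mathsf D_j(1)=\sum_{i=0}^jq_1^i\ch L_\g(i\theta).$$
Now set $q_1=1$, as in \cite{FL}. Every character $\chi$ of $G$ becomes invariant under the affine Weyl group, so $\mathsf D_j(\chi)=\chi\,\mathsf D_j(1)$. The claim follows from \eqref{eq:chD} and \eqref{eq:K}.

\medskip
We can now define the filtration. Let $\Delta=\prod_{i<j}(x_i-x_j)$. Every $f\in\A$ is a finite sum of components
$$f_{\mathbf j}\in K_{j_1}\ot\cdots\ot K_{j_n}\ot R[1/\Delta],\qquad\mathbf j\in\mathbb Z_{\ge0}^n .$$
Order the multidegrees $\mathbf j$ lexicographically. By symmetry, the largest $\mathbf j$ with $f_{\mathbf j}\ne0$ is a partition. Let $\A_{\le\lambda}$ consist of the $f$ such that $f_{\mathbf j}=0$ for all $\mathbf j>\lambda$. We identify $\gr_\lambda\A$ with $\{f_\lambda\mid f\in\A_{\le\lambda}\}$.

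The functions $x_i$ and $s_i$ have bidegrees $(1,0)$ and $(0,1)$, and a linear function of $\xi_i$ has bidegree $(1,1)$. So the $\A_{\le\lambda}$ are bigraded $G$-submodules, and only finitely many $\lambda$ contribute to each bidegree.

For $u=u_1\ot\cdots\ot u_k\in(L^*)^{\ot k}$ put
$$F_u=\prod_{m=1}^k\big\la u_m,\,v_1(x_1)\cdots v_{c_m}(x_{c_m})\one\big\ra,$$
and extend this definition linearly in $u$. Each $F_u$ has multidegree $\lambda$ and is invariant under the stabilizer of $\lambda$. Choose a graded $G$-submodule $U\subset(L^*)^{\ot k}$ that restricts isomorphically onto $\D_\lambda^*$.

\step{5}{The map $\phi\ot u\mapsto\phi F_u$ is an isomorphism $R^\lambda\ot U\to\gr_\lambda\A$. The functions \eqref{eq:Phi} generate $\A$.}

The product $\Phi_{0,\one^*,\phi_0}\prod_m\Phi_{c_m,u_m,\phi_m}$ lies in $\A_{\le\lambda}$, and its $\lambda$-component is
$$\phi_0(x_1,\dots,x_n)\prod_m\phi_m(x_{c_m+1},\dots,x_n)\cdot F_u .$$
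The coefficients that occur here span a subring of $R^\lambda$. Taking differences of power sums shows that it contains the power sums in each block of variables, so it is all of $R^\lambda$. Thus $R^\lambda F_u\subset\gr_\lambda\A$, and these elements are leading terms of polynomials in the functions \eqref{eq:Phi}.

For the opposite inclusion, let $g\in G[z]$, and let $g_t=g(t+z)\in G[[z]]$ act on $V$. For a function $F$ of multidegree $\lambda$ define a rational function of $x$ by
\begin{equation}\label{eq:eval}
F[g]=\frac{F(g_{x_1}e_\theta,\dots,g_{x_n}e_\theta;\,x)}{\prod_{i<j}(x_i-x_j)^{2\lambda_j}} .
\end{equation}
Exactly $\lambda_j$ columns have length at least $j$. So Step 1 and \eqref{eq:FK} give
$$F_u[g]=\big\la u,\ g\big(w_{c_1}(x)\ot\cdots\ot w_{c_k}(x)\big)\big\ra\in R .$$
Let $F_1,\dots,F_N$ correspond to a homogeneous basis of $U$. The $G[z]$-orbit of $w_{c_1}\ot\cdots\ot w_{c_k}$ spans $\D_\lambda$. Hence there are $g^1,\dots,g^N\in G[z]$ such that the polynomial matrix $M=(F_a[g^b])$ is invertible at $x=0$. In particular the $F_a$ are linearly independent over $\C(x)$. By Step 4, they form a basis of $K_{\lambda_1}\ot\cdots\ot K_{\lambda_n}\ot\C(x)$.

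Let $F\in\gr_\lambda\A$ be homogeneous, and write $F=\sum_a\phi_aF_a$ with $\phi_a\in\C(x)$. Proposition \ref{prop:div} below says that every $F[g^b]$ is a polynomial. Therefore $\phi_a\det M\in R$, and $\phi_a$ is regular at the origin. Being homogeneous, it is a polynomial. It lies in $R^\lambda$ because $F$ and the $F_a$ are invariant under the stabilizer of $\lambda$. This proves the first assertion, and the second follows by induction on $\lambda$.

\medskip
Theorem \ref{thm:main} is thereby reduced to Proposition \ref{prop:div}, whose proof uses only Steps 1 and 2.

\section{Leading Terms Vanish on the Diagonals}

We let the $x_i$ collide inside a family of instantons that involves only the root $\theta$. The action of $G[z]$ then carries the conclusion to all the points in \eqref{eq:eval}.

\begin{prop}\label{prop:div}
If $f\in\A_{\le\lambda}$ and $g\in G[z]$, then $f_\lambda[g]\in R$.
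\end{prop}

\begin{proof}
By Step 1 of the last section, the pullback of $f$ by the automorphism $g$ of $\M$ is $f(g_{x_1}v_1,\dots,g_{x_n}v_n;x)$. This substitution is linear in each $v_i$, so it preserves multidegrees. We may therefore assume that $g=1$. Put
$$c_{\mathbf j}(x)=f_{\mathbf j}(e_\theta,\dots,e_\theta;x)\in R[1/\Delta].$$
We must show that $c_\lambda$ vanishes to order $2\lambda_j$ along $x_i=x_j$, for each $i<j$.

Let $r(z)$ be a polynomial of degree less than $n$. When the $x_i$ are distinct, write
$$\frac{r(z)}{P(z)}=\sum_i\frac{\rho_i}{z-x_i},\qquad\rho_i=\frac{r(x_i)}{P'(x_i)} .$$

\step{1}{The function $\tilde f=\sum_{\mathbf j}c_{\mathbf j}(x)\rho^{\mathbf j}$ is a polynomial in $x$ and the coefficients of $r$.}

For arbitrary $x\in\C^n$, expand $r/P$ at infinity and set
$$\Psi(y)=y^n\exp\big(y^{-1}e_\theta\ot r/P\big)\one .$$
Its matrix coefficients are polynomial in $(x,r)$. The modes of $e_\theta$ commute, the nonnegative ones annihilate $\one$, and $e_\theta(x_i)^2\one=0$. So for distinct $x_i$ we have
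$$\Psi(y)=\prod_i\big(y+\rho_ie_\theta(x_i)\big)\one .$$
By continuity, $\Psi(y)$ is a polynomial in $y$ for every $x$. By \eqref{eq:FK},
$$\Psi(0)=\pm\prod_ir(x_i)\cdot w_n(x).$$
The vector $w_n(x)$ is a $G^-$-translate of an extremal vector, so it is nonzero and lies over $\GR$. The same is true of $\Psi(y)$ for $y\ne0$, by definition. We have thus obtained a morphism from the open set $\prod_ir(x_i)\neq0$ to $\M$. Where $\Delta\ne0$ it equals $\iota(\rho_1e_\theta,\dots,\rho_ne_\theta;x)$, so it pulls $f$ back to $\tilde f$.

Hence $\tilde f$ is regular where $\prod_ir(x_i)\ne0$. By its formula, it is also regular where $\Delta\ne0$. These two polynomials have no common factor, so $\tilde f$ is regular everywhere.

\step{2}{For $i<j$, the function $c_\lambda$ vanishes to order $2\lambda_j$ along $x_i=x_j$.}

Put $a=\lambda_i$, $b=\lambda_j$ and $t=x_i-x_j$. Let $\mathcal O$ be the localization of $R$ at the prime ideal $(t)$. With $\alpha=\rho_i+\rho_j$ and $\beta=t\rho_i$ we have
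$$\frac{\rho_i}{z-x_i}+\frac{\rho_j}{z-x_j}=\frac{\alpha}{z-x_j}+\frac{\beta}{(z-x_i)(z-x_j)} .$$
So $\alpha$, $\beta$ and the $\rho_m$ with $m\ne i,j$ are linear coordinates on the space of polynomials $r$ over $\mathcal O$.

Let $h$ be the coefficient of $\prod_{m\ne i,j}\rho_m^{\lambda_m}$ in the part of $\tilde f$ of degree $|\lambda|$ in $r$. By Step 1, $h\in\mathcal O[\alpha,\beta]$. It is a form of degree $a+b$ in $\rho_i,\rho_j$. Neither variable occurs in it with exponent greater than $a$, since otherwise some permutation of a multidegree of $f$ would exceed $\lambda$. Hence
$$h=(\rho_i\rho_j)^b\,h'=\big(\beta(t\alpha-\beta)\big)^b\,t^{-2b}h',$$
where $h'$ is a form of degree $a-b$ over $\C(x)$. The polynomial $\beta(t\alpha-\beta)$ is primitive over $\mathcal O$, so Gauss's lemma gives $t^{-2b}h'\in\mathcal O[\alpha,\beta]$. Now take $\alpha=1$ and $\beta=t$, that is, $\rho_i=1$ and $\rho_j=0$. The value of $h'$ there is $c_\lambda$, so $c_\lambda\in t^{2b}\mathcal O$.
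\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Generators and Normality}

The generating set \eqref{eq:Phi} is infinite. We shall replace it by the coefficients of two series, which account for the two sums in \eqref{eq:conj}.

Let $\Theta(y)=\la\one^*,\Psi(y)\ra$, a monic polynomial of degree $n$. Where $\Theta(y)\ne0$, there is a unique $S(y)\in G^-$ such that
\begin{equation}\label{eq:S}
\Psi(y)=\Theta(y)\,S(y)\one .
\end{equation}
Expanding at $y=\infty$, we define $\tau_p\in\A$ and $\sigma_{a,b}\in\g\ot\A$ by
$$\log\big(y^{-n}\Theta\big)=\sum_{p\ge1}\tau_p\,y^{-p},\qquad
\log S=\sum_{a,b\ge0}\sigma_{a,b}\,z^{-a-1}y^{-b-1}.$$
By Step 3 of Section 3, the commuting derivations
$$\eta_a=\sum_ix_i^a\frac{\partial}{\partial s_i}\qquad(a\ge0)$$
preserve $\A$. By \eqref{eq:iota}, $\eta_0$ acts on $\Psi$, $\Theta$ and $S$ as $\partial_y=\partial/\partial y$. Put
$$\tau_{a,b}=\eta_1^a\,\tau_{a+b}\qquad(a+b\ge1).$$
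The function $\tau_{a,b}$ is $G$-invariant of bidegree $(a,b)$. The map $\sigma_{a,b}:\M\to\g$ is $G$-equivariant of bidegree $(a+1,b+1)$. Let $\mm\subset\A$ be the ideal spanned by the elements of positive total degree. By Theorem \ref{thm:main}, $\A=\C\oplus\mm$.

\begin{thm}\label{thm:gen}
The ring $\A$ is generated by the $\tau_{a,b}$ with $1\le a+b\le n$ and the coordinates of the $\sigma_{a,b}$ with $a+b\le n-1$. These functions give a basis of $\mm/\mm^2$. As a $G\times SL_2$-module, $\mm/\mm^2$ is \eqref{eq:conj}.
\end{thm}

The main point is to control the derivatives of $S$ and $\Theta$. Let $\A^\sigma$ be the subalgebra generated by the coordinates of all the $\sigma_{a,b}$. Write
$$S^{-1}\partial_yS=\sum_{a\ge0}N_az^{-a-1},\qquad N_a\in\g\ot\A^\sigma[[y^{-1}]].$$

\begin{prop}\label{prop:flow}
For all $a,b\ge0$,
\begin{align}
S^{-1}\eta_aS&=\sum_{m\ge0}N_{a+m}\,z^{-m-1},\label{eq:flowS}\\
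(\eta_a\eta_b-\partial_y\eta_{a+b})\log\Theta&=-\frac12\sum_{l=0}^{a-1}\sum_{m=0}^{b-1}\big(N_{l+m},N_{a+b-2-l-m}\big).\label{eq:flowT}
\end{align}
\end{prop}

\begin{proof}
It suffices to check these identities at a point $(v,x)\in X$, for a value of $y$ at which $\Theta(y)$ and all the $y_i=y+s_i$ are nonzero. Let $\gamma\in\Gamma$ be as in Step 2 of Section 3. Then $S\in\gamma G[z]$, so $S\in\Gamma$. By \eqref{eq:glue}, the expansion of $S$ at $x_i$ has the form
$$\exp\Big(\frac{\xi_i}{y_i(z-x_i)}\Big)\,g_i,\qquad g_i\in G[[z-x_i]].$$

We keep $S$ and $\Theta$ fixed, and replace each $s_i$ by $s_i+\epsilon_i$. Let $\Psi^\epsilon$ be the new value of $\Psi(y)$. In $V$ we have
$$\exp\big(-y_i^{-1}(\xi_i)_{(-1)}\big)(y_i+\epsilon_i+\xi_i)=y_i+\epsilon_i-\epsilon_iy_i^{-1}\xi_i .$$
Applying $g_i^{-1}$ turns this into $y_i\big(1+\epsilon_i(\kappa_i+\nu_i)\big)$, where $\kappa_i\in\C$ and $\nu_i\in\OO$ do not depend on $\epsilon$. Since $\mu_x$ intertwines the projective actions of $S^{-1}$, we obtain
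\begin{equation}\label{eq:vary}
\Psi^\epsilon=\Theta\cdot S\prod_i\Big(1+\epsilon_i\big(\kappa_i+\nu_i(x_i)\big)\Big)\one .
\end{equation}
The scalar in front does not depend on $\epsilon$, and it is found by setting $\epsilon=0$.

Pair \eqref{eq:vary} with $\one^*$, which is fixed by $S$. We have $\la\one^*,\nu_i(x_i)\one\ra=0$, and $\la\one^*,\nu_i(x_i)\nu_j(x_j)\one\ra=(\nu_i,\nu_j)(x_i-x_j)^{-2}$. Therefore
$$\frac{\partial\log\Theta}{\partial s_i}=\kappa_i,\qquad
\frac{\partial^2\log\Theta}{\partial s_i\,\partial s_j}=\frac{(\nu_i,\nu_j)}{(x_i-x_j)^2}\quad(i\ne j).$$
It follows that the derivative of $S\one=\Psi/\Theta$ with respect to $s_i$ is $S\nu_i(x_i)\one$. The map $\xi\mapsto\xi\one$ is injective on $\operatorname{Lie}G^-$, so
$$S^{-1}\frac{\partial S}{\partial s_i}=\frac{\nu_i}{z-x_i}.$$
This gives $N_a=\sum_ix_i^a\nu_i$, and then \eqref{eq:flowS}.

In $\eta_a\eta_b-\eta_0\eta_{a+b}$ the terms $\partial^2/\partial s_i^2$ cancel. Symmetrizing the others, we find that the left side of \eqref{eq:flowT} is
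$$-\frac12\sum_{i\ne j}\frac{x_i^a-x_j^a}{x_i-x_j}\cdot\frac{x_i^b-x_j^b}{x_i-x_j}\,(\nu_i,\nu_j).$$
The two quotients are polynomials, and $(\nu_i,\nu_i)=0$ because $\nu_i$ is nilpotent. So we may include the terms with $i=j$. Expanding the quotients gives \eqref{eq:flowT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We prove generation without the bounds on $a+b$, then impose the bounds, and finally check minimality.

\step{1}{The ring $\A$ is generated by $\A^\sigma$ and all the $\tau_{a,b}$.}

Let $\A'$ be the subalgebra generated by $\A^\sigma$, the $\tau_p$, and the $\eta_a\tau_p$. By \eqref{eq:flowS}, $\A^\sigma$ is stable under every $\eta_b$. By \eqref{eq:flowT}, so is $\A'$. By \eqref{eq:S}, $\A'$ contains the Pl\"ucker coordinates. For $Y=\sum Y_az^a$, the function \eqref{eq:shear} is $\exp(\sum Y_a\eta_a)\la u,\Psi(0)\ra$, so it lies in $\A'$. Hence $\A'$ contains the functions \eqref{eq:Phi}, and $\A'=\A$.

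Induction on $a\ge1$, using \eqref{eq:flowT}, gives
$$\eta_1^a\log\Theta\equiv\partial_y^{a-1}\eta_a\log\Theta\pmod{\A^\sigma[[y^{-1}]]}.$$
Compare the coefficients of $y^{-p-a+1}$. They show that $\eta_a\tau_p$ is a multiple of $\tau_{a,p-1}$ plus an element of $\A^\sigma$. Finally, $\eta_0\tau_p$ is a constant or a multiple of $\tau_{p-1}$.

\step{2}{We have $\tau_{a,b}\in\mm^2$ for $a+b>n$, and $\sigma_{a,b}\in\g\ot\mm^2$ for $a+b\ge n$.}

Modulo $\mm^2$, equation \eqref{eq:S} reads
$$y^{-n}\Psi(y)\equiv\one+\sum_p\tau_p\,y^{-p}\one+\sum_{a,b}y^{-b-1}(\sigma_{a,b})_{(-a-1)}\one .$$
The left side has degree at most $n$ in $y^{-1}$. Hence $\tau_p\equiv0$ for $p>n$, and $\sigma_{0,p}\equiv0$ for $p\ge n$. The derivation $\eta_1$ has total degree zero, so it acts on $\mm/\mm^2$. By \eqref{eq:flowS},
\begin{equation}\label{eq:raise}
\eta_1\sigma_{a,b}\equiv-b\,\sigma_{a+1,b-1}\qquad(b\ge1).
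\end{equation}
Applying powers of $\eta_1$ to $\tau_p$ and $\sigma_{0,p}$ proves the claim. Since $\A$ is graded, the functions listed in the theorem generate it.

\step{3}{The listed functions are linearly independent modulo $\mm^2$.}

Each $\tau_{a,b}$ spans a trivial $G$-module, and the coordinates of each $\sigma_{a,b}$ span a quotient of the simple module $\g^*$. Within each family the bidegrees are distinct. So it suffices to show that no listed $\tau_{a,b}$ or $\sigma_{a,b}$ vanishes modulo $\mm^2$. Applying $\eta_1^b$ and using \eqref{eq:raise}, we may assume that $b=0$.

By \eqref{eq:iota}, $\tau_p$ equals $(-1)^{p-1}p^{-1}\sum_is_i^p$ plus terms of lower degree in the $s_i$. Together with the formula for $\Psi_1$, this gives
$$\tau_{p,0}=(-1)^{p-1}(p-1)!\sum_ix_i^p,\qquad\sigma_{p,0}=\sum_ix_i^p\,\xi_i .$$
The part of $\A$ of bidegree $(*,0)$ is $R^{\mathfrak S_n}$, in which the first $n$ power sums are indecomposable. Taking leading terms identifies the part of bidegree $(*,1)$ with $R^{\mathfrak S_1\times\mathfrak S_{n-1}}\ot V^*$. The first factor is free over $R^{\mathfrak S_n}$ with basis $1,x_1,\dots,x_1^{n-1}$. Hence $\sigma_{p,0}\not\equiv0$ for $p<n$.

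The bidegrees of our basis determine the character of $\mm/\mm^2$, and it is the character of \eqref{eq:conj}.
\end{proof}

\begin{cor}\label{cor:normal}
For every $G$ and $n$ we have $\C[\mathcal U]=\A$. In particular, the Uhlenbeck space is normal.
\end{cor}

\begin{proof}
Restriction embeds $\C[\mathcal U]$ in $\A$. The $\tau_p$ are polynomials in the Pl\"ucker coordinates. So are the coordinates of $\sigma_{a,b}$, as one sees by induction on $a$ from the component of \eqref{eq:S} in $L_{a+1}$. For $t\in\C$, the function
$$\exp(t\eta_1)\tau_p=\sum_{a=0}^p\frac{t^a}{a!}\,\tau_{a,p-a}$$
is a $GL_2$-translate of $\tau_p$. It is therefore a polynomial in the Pl\"ucker coordinates for another choice of $(z,y)$. Letting $t$ vary, we see that $\tau_{a,p-a}\in\C[\mathcal U]$. By Theorem \ref{thm:gen}, $\C[\mathcal U]=\A$. This ring is integrally closed because $\M$ is smooth and irreducible.
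\end{proof}

\section{The Partition Function}

It remains to read off the character
$$Z_n=\sum_{d,c}q_1^dq_2^c\,\ch\A_{d,c}$$
in terms of the crystal $\B$. For a partition $\lambda$ with at most $n$ parts, let $\mathcal T_\lambda\subset\B(\Lambda_0)^{\ot\lambda_1}$ be the set in Theorem \ref{thm:LLM} for $k_c=\lambda_c-\lambda_{c+1}$. An element $T\in\mathcal T_\lambda$ has one tensor factor for each column of $\lambda$.

\begin{prop}\label{prop:tab}
The factor of $T$ belonging to a column of length $c$ is a path with $p_k=\emptyset$ for all $k\ge c$.
\end{prop}

\begin{proof}
The paths with this property form the subset $\mathcal P_c=\mathbf u\ot\B^{\ot c}$ of $\B(\Lambda_0)\cong\B(\Lambda_0)\ot\B^{\ot c}$. We have $\tilde f_0\mathbf u=\mathbf u\ot b_\theta$ and $\tilde f_0^2\mathbf u=0$. So every power of $\tilde f_0$ maps $\mathcal P_c$ into $\mathcal P_{c+1}\cup\{0\}$. For $i\ne0$ we have $\varphi_i(\mathbf u)=0$, so $\tilde f_i$ preserves $\mathcal P_{c+1}\cup\{0\}$. Hence $\mathfrak F\mathcal P_c\subset\mathcal P_{c+1}$.

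A power of $\tilde f_i$ acts on a tensor product by a power of $\tilde f_i$ on each factor. The factor in question therefore lies in $\mathfrak F^c\{\mathbf u\}\subset\mathcal P_c$.
\end{proof}

We may thus view $T$ as a \emph{tableau}: a filling of the diagram of $\lambda$ by elements of $\B$, in which a column of length $c$ reads $p_0,\dots,p_{c-1}$. Let $\overline{\wt}\,T$ be the sum of the $\g$-weights of its entries, and let $E(T)$ be the sum of the energies $E(\mathbf p)$ of its columns.

The energy is computed from the values
\begin{equation}\label{eq:H}
H(\emptyset\ot b)=1\quad(b\ne\emptyset),\qquad H(b_\theta\ot b)=\varepsilon_0(b)\quad(b\in\B).
\end{equation}
The first holds because $\tilde f_0(\emptyset\ot\emptyset)=\emptyset\ot b_\theta$. If $\varepsilon_0(b)=0$, then $\tilde f_0(\emptyset\ot b)=b_\theta\ot b$, and further applications of $\tilde f_0$ act on the second factor. This gives the second. Every maximal vector of $\B\ot\B$ for $\g$ has first factor $\emptyset$ or $b_\theta$, so these values determine $H$. (In particular $H(b_\theta\ot b_\beta)=0$ for a root $\beta$ orthogonal to $\theta$, a case that should be added to the table in \cite[\S6]{BFKL}.)

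Write $(a;q)_m=\prod_{i=0}^{m-1}(1-aq^i)$, and let $m_j(\lambda)$ be the number of $i\le n$ with $\lambda_i=j$, including $j=0$.

\begin{thm}\label{thm:char}
For every $G$ and $n$,
\begin{equation}\label{eq:Z}
Z_n=\sum_{\lambda_1\ge\dots\ge\lambda_n\ge0}\frac{q_2^{|\lambda|}}{\prod_{j\ge0}(q_1;q_1)_{m_j(\lambda)}}\sum_{T\in\mathcal T_\lambda}q_1^{E(T)}\,e^{\overline{\wt}\,T}.
\end{equation}
Equivalently, with $Z_0=1$ and the operators $\mathsf D_j$ of \eqref{eq:chD},
$$\sum_{n\ge0}Q^nZ_n=\cdots\frac1{(Qq_2^2\mathsf D_2;q_1)_\infty}\,\frac1{(Qq_2\mathsf D_1;q_1)_\infty}\,\frac1{(Q\mathsf D_0;q_1)_\infty}\,(1).$$
\end{thm}

\begin{proof}
The Hilbert series of $R^\lambda$ is $\prod_j(q_1;q_1)_{m_j(\lambda)}^{-1}$. The diagram automorphism of $\g$ that sends each module to its dual acts on $L$ and preserves the lines $\C w_c$. So the graded pieces of $\D_\lambda$ are self-dual $G$-modules, and Theorem \ref{thm:main} gives
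$$Z_n=\sum_\lambda\frac{q_2^{|\lambda|}\,\ch\D_\lambda}{\prod_j(q_1;q_1)_{m_j(\lambda)}} .$$
By Theorems \ref{thm:path} and \ref{thm:LLM}, $\ch\D_\lambda$ is the inner sum in \eqref{eq:Z}. For the second formula, use \eqref{eq:chD} instead, together with Euler's identity $\sum_ma^m/(q;q)_m=1/(a;q)_\infty$.
\end{proof}

\begin{ex}
Let $G=E_8$ and $n=2$, and denote representations by their dimensions. By \eqref{eq:H}, the energy function takes the values $2,1,0,0,0$ on the components $\mathbf{27000}$, $\mathbf{30380}$, $\mathbf{3875}$, $\mathbf{248}$, $\mathbf 1$ of $\B(\theta)\ot\B(\theta)$. Counting elements shows that $\mathcal T_{(1,1)}=\B\ot\B$. Hence
\begin{align*}
\ch\D_{(1,1)}&=\mathbf 1+\mathbf{248}\,q_1+(\mathbf 1+\mathbf{248}+\mathbf{3875})\,q_1^2\\
&\qquad+(\mathbf{248}+\mathbf{30380})\,q_1^3+\mathbf{27000}\,q_1^4 ,
\end{align*}
and the coefficient of $q_2^2$ in $Z_2$ is
$$\frac{\mathbf 1+\mathbf{248}\,q_1+\mathbf{27000}\,q_1^2}{(1-q_1)^2}+\frac{\ch\D_{(1,1)}}{(1-q_1)(1-q_1^2)} .$$
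In particular $\dim\A_{2,2}=31873$. There are $31874$ monomials of bidegree $(2,2)$ in the generators of Theorem \ref{thm:gen}, so exactly one relation occurs in this bidegree.
\end{ex}

Because $GL_2$ acts on $\M$, the series \eqref{eq:Z} is symmetric in $q_1$ and $q_2$. The two variables play quite different roles in the formula, one counting energy and the other counting boxes. It would be interesting to have a bijection that exchanges them.

\end{document}
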